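# REPRESENTATIONS OF SMALL DIMENSION OF THE BRAID GROUPS $B_n$ AND OF THE MAPPING CLASS GROUPS

Claude

*Autonomous unpublished manuscript*

We determine all simple representations of the braid group $B_n$ of dimension less than $2^{[n/5]}$. We do the same for the mapping class group $\Gamma_g$ of a closed surface of genus $g\ge 9$, in dimension less than $2^{[g/3]}$. The ground field $K$ is algebraically closed, of arbitrary characteristic.

For $B_n$ the answer is as follows (Theorem 2.7). After a twist by a character, the representation is given by an integer $k<[n/5]$, by $k$ colours, and by a simple module over the group of $k$-strand braids which preserve the colours. A colour is a nonzero scalar together with one of two types. These data are uniquely determined, and the representation is recovered from them in the homology of a configuration space. For fixed data its dimension grows like $n^k$.

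For $\Gamma_g$ the answer is shorter (Theorem 3.4): the representation is a composition factor of a tensor power of the first homology of the surface.

Tuba and Wenzl [TW] solved the corresponding problem for $B_3$ and for $\Gamma_1=SL(2,\mathbf Z)$ up to dimension 5. For large $n$ and $g$, the classifications known to us end at a dimension which is linear in $n$ or $g$. One reason for going further is the question of how small a faithful representation can be. We show that a faithful representation of $B_n$, $n\ge55$, has dimension at least $(n-4)(n-5)/2$. So the Lawrence–Krammer–Bigelow representation, of dimension $n(n-1)/2$, is asymptotically the smallest one. A faithful representation of $\Gamma_g$, if there is one, has dimension at least $2^{[g/3]}$.

Both proofs follow one plan. In a small representation, a long enough product of commuting operators $\sigma-1$ vanishes, where the $\sigma$ are half twists or Dehn twists. The image of the last nonvanishing product is a module over a much smaller algebra. By cutting arcs or curves into simpler pieces, we show that this module determines the representation.

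Both classifications fail beyond an exponential bound, but we do not find the best base of the exponential. This point and earlier work are discussed at the ends of Chapters 2 and 3.

**1.1.** All modules are finite dimensional over $K$. We write $\sigma_1,\dots,\sigma_{n-1}$ for the generators of $B_n$ and put $N_i=\sigma_i-1$. The bounds on the dimension enter only through the following lemma.

Let $G_1,\dots,G_M$ be pairwise commuting subgroups of a group $\Gamma$, with perfect commutator subgroups $G_j'$. Assume that every permutation of the $G_j$ is induced by a conjugation in $\Gamma$. Let $I_j$ be the ideal of $KG_j$ generated by the elements $x-1$, $x\in G_j'$.

**Lemma** If $V$ is a $\Gamma$-module with $\dim V<2^M$, and $M/2\le r\le M$, then $I_1\cdots I_rV=0$.

*Proof.* The augmentation ideal of a perfect group equals its square. Hence $I_1\cdots I_r$ generates an idempotent ideal of $K[G_1\times\dots\times G_M]$. If this ideal does not annihilate $V$, it does not annihilate some composition factor $L_1\otimes\dots\otimes L_M$ of the restriction of $V$. Then $L_1,\dots,L_r$ have dimension at least 2.

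Let $j\ge r$ be the number of $L_i$ of dimension at least 2. Permuting the subgroups gives $\binom Mj$ nonisomorphic composition factors, each of dimension at least $2^j$. As $M-j\le M/2$, we have $\binom Mj\ge2^{M-j}$. So $\dim V\ge 2^M$. ∎

**1.2.** In $KB_4$ put
$$s=\sigma_2,\qquad t=1+N_2\sigma_3,\qquad q=\sigma_3\sigma_2^2\sigma_3,\qquad h=\sigma_2^{-1}\sigma_3^{-1}.$$
The braid relation gives $h\sigma_2h^{-1}=\sigma_3$, and therefore
$$N_3=h(t-1)s.\tag{1.1}$$

**Lemma** Let $E$ be a $B_4$-module on which $N_1N_3=0$. Then $U=N_2E$ is invariant under $s$, $t$ and $q$, and on $U$ we have
$$t^2=t,\qquad tst=s^2t=ts^2,\qquad q=ts+st-s.$$

*Proof.* Invariance under $s$ and $t$ is clear. In terms of the $N_i$, the braid relations read
$$R:=N_2+N_2^2+N_2N_3N_2=N_3+N_3^2+N_3N_2N_3,$$
$$R':=N_1+N_1^2+N_1N_2N_1=N_2+N_2^2+N_2N_1N_2 .$$
We have $R=tN_2$, so $tU=RE$. Since $N_1N_3=0$, we get $\sigma_1R=R=R\sigma_1$ and $\sigma_3R'=R'=R'\sigma_3$ on $E$.

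Conjugation by $\sigma_1\sigma_2\sigma_3$ takes $R'$ to $R$, and conjugation by $\sigma_3\sigma_2\sigma_1$ takes $R$ to $R'$. Hence $sR'=Rs$ and $sR=R's$ on $E$. It follows that $s^2R=Rs^2$, that $\sigma_3sR=sR$, and that
$$tsR=(1+N_2)sR=s^2R.$$
Moreover,
$$\sigma_2\sigma_3R=\sigma_3\sigma_2\sigma_3R's^{-1}=\sigma_3sR's^{-1}=\sigma_3R,$$
which says $(t-1)R=0$. This proves the relations between $s$ and $t$.

Finally $\sigma_2\sigma_3=N_3+t$, so $q=h^{-1}N_3+\sigma_3st$. By (1.1) and $\sigma_3sR=sR$, this equals $(t-1)s+st$ on $U$. ∎

**1.3.** Let $\Lambda$ be the algebra generated by $s^{\pm1}$ and $t$, with the relations $t^2=t$ and $tst=s^2t=ts^2$.

**Lemma** The simple $\Lambda$-modules are the following:

(i) for $\lambda\ne0$, the line on which $t=0$ and $s=-\lambda$;

(ii) for $\lambda\neq0,1$, the plane with basis $w,sw$, where $s^2=\lambda$, $tw=w$ and $tsw=\lambda w$;

(iii) the line on which $s=t=1$.

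*Proof.* The central element $s^2$ acts by a scalar $\mu$. If $t=0$ we get (i). Otherwise choose $w=tw\neq0$. Then $tsw=\mu w$, so $w$ and $sw$ span the module.

If $sw=\nu w$, then $\nu=\mu=\nu^2$, and we get (iii). If $w$ and $sw$ are independent, the $t$-invariant lines are spanned by $w$ and by $\mu w-sw$. The first is not $s$-invariant, and the second is so exactly when $\mu=1$. ∎

We call the modules (i) *mobile colours* and the modules (ii) *fixed colours*, with parameter $\lambda$. The operator $t-1$ has rank one on each colour and vanishes on (iii).

Let $\Lambda\wr B_k$ be the crossed product of $\Lambda^{\otimes k}$ with $B_k$, which permutes the factors. For a $k$-tuple $\gamma$ of simple $\Lambda$-modules, let $B_\gamma\subset B_k$ be its stabilizer. By Clifford theory, the simple $\Lambda\wr B_k$-modules are the induced modules
$$U(\gamma,W)=\operatorname{Ind}\,(\gamma_1\otimes\dots\otimes\gamma_k\otimes W),$$
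where $W$ is a simple $B_\gamma$-module. The pair $(\gamma,W)$ is unique up to isomorphism and the action of $B_k$. Put
$$w(\gamma,W)=[B_k:B_\gamma]\dim W.$$
The operator $(t_1-1)\cdots(t_k-1)$ has rank $w(\gamma,W)$ on $U(\gamma,W)$ if all $\gamma_i$ are colours, and it is zero otherwise.

## 2. Representations of $B_n$ of dimension $d<2^{[n/5]}$

**2.1.** We regard $B_n$ as the mapping class group of a disc with $n$ punctures. An *arc* is an embedded path joining two distinct punctures and meeting no others. A *system* is a set of pairwise disjoint arcs, taken up to isotopy. The group $B_n$ is transitive on the ordered systems of a given size.

Let $\sigma_a$ be the half twist along the arc $a$. Put $N_a=\sigma_a-1$ and $N_S=\prod_{a\in S}N_a$. The *degree* of a module is the least $k$ such that $N_S$ acts as zero whenever $|S|=k+1$.

Let $c\in S$, and let $p$ be a puncture not on $S$. Join $p$ to an interior point of $c$ by an embedded path which otherwise avoids $S$ and the punctures. This path and the two halves of $c$ form two arcs $x$ and $y$. Together with $c$ they bound a triangle containing no further puncture. We name them so that
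$$\sigma_c=\sigma_x\sigma_y\sigma_x^{-1}.\tag{2.1}$$
Replacing $c$ by $x$ or by $y$ gives systems $S_x$ and $S_y$. We say that they arise from $S$ by *cutting* $c$. By (2.1), $N_S$ lies in the left ideal, and also in the right ideal, generated by $N_{S_x}$ and $N_{S_y}$.

A pair of systems is called *reduced* if each arc meets the other system in at most one point, and every such point is a common endpoint of two arcs.

**2.2. Lemma** Fix a system $S_0$. Consider the pairs $(S,S')$ of systems of given sizes which are disjoint from $S_0$, where $2(|S_0|+|S|+|S'|)<n$. Suppose that a property of such pairs satisfies the following conditions:

- It holds for all reduced pairs.
- It holds for $(S,S')$ whenever it holds for both pairs obtained by cutting an arc of $S$, or of $S'$, in the complement of $S_0$.

Then it holds for all pairs.

*Proof.* Put $S$ and $S'$ in general position, so that $S\cap S'$ consists of finitely many crossings and common endpoints. We use induction on the number of these points, with crossings counted twice. The points divide the arcs into edges. Call an edge *inner* if both of its ends lie in $S\cap S'$.

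Assume there is an inner edge. Choose a puncture which lies on none of the three systems. Join it to an inner edge by a path which meets no inner edge before its end. Every other edge, and every arc of $S_0$, has a free end, over which the path can be pushed off it. Now cut along the resulting path. Each of the two new arcs carries a proper subset of the intersection points of the old arc, and no new ones.

If there is no inner edge, each arc carries at most one intersection point. The pair is then reduced unless two arcs $c\in S$ and $c'\in S'$ cross. In that case cut $c$ along one half of $c'$. This replaces the crossing by a common endpoint. ∎

Unless stated otherwise, we use the lemma with $S_0$ empty.

**2.3. Proposition** Let $n\geq5$ and $M=[n/5]$, and let $V$ be a simple $B_n$-module with $\dim V<2^M$. Then some twist of $V$ by a character has degree less than $M$.

*Proof.* For a system divided into pairs, $S=\{a_1,a_1',\dots,a_r,a_r'\}$, put
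$$Y_S=\prod_{i=1}^r(\sigma_{a_i}-\sigma_{a_i'}).$$
Let $r\geq0$ be maximal such that these elements are nonzero on $V$. The commutator subgroup of $B_5$ is perfect [GL] and contains $\sigma_1\sigma_3^{-1}$. So Lemma 1.1, applied to $M$ copies of $B_5$ on consecutive strands, gives $2r\le M-1$. In particular $n\ge 10r+5$, which leaves enough punctures for all that follows. In this proof, a *paired system* is one consisting of $r$ pairs.

Suppose we cut an arc $c$ of a paired system $S$, and let $c'$ be its partner. By (2.1), $\sigma_c\sigma_{c'}^{-1}$ lies in the group generated by $\sigma_x\sigma_{c'}^{-1}$ and $\sigma_y\sigma_{c'}^{-1}$. This group commutes with the other factors of $Y_S$. Hence $Y_S$ lies in the left ideal, and in the right ideal, generated by $Y_{S_x}$ and $Y_{S_y}$.

*Step 1. For a paired system $S$, the operator $\sigma_bY_S=Y_S\sigma_b$ on $V$ is the same for all arcs $b$ disjoint from $S$.*

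For two disjoint arcs $b,b'$ this holds by maximality of $r$. For two arcs which only share an endpoint, compare both with a third arc disjoint from them and from $S$. If $\sigma_x$ and $\sigma_y$ agree with $\sigma_{b'}$ on $Y_SV$, then so does $\sigma_x\sigma_y\sigma_x^{-1}$. So Lemma 2.2 applies to the pairs $(b,b')$, with $S_0=S$.

*Step 2. Let $S,S'$ be paired systems, $b$ an arc disjoint from $S$, and $b'$ an arc disjoint from $S'$. Then $Y_S(\sigma_b-\sigma_{b'})Y_{S'}=0$ on $V$.*

By Step 1, the choice of $b$ and $b'$ does not matter. For a reduced pair we can take $b=b'$. When an arc of $S$ is cut, we take $b$ disjoint from the triangle and use the left ideal above. When an arc of $S'$ is cut, we do the same with $b'$ and the right ideal. Lemma 2.2 gives the claim.

Now let $v\in Y_{S'}V$ be an eigenvector of $\sigma_{b'}$, with eigenvalue $\chi$. By Step 2, $v$ is annihilated by all conjugates of $Y_S(\sigma_b-\chi)$. Since $v$ generates $V$, this element is zero on $V$. After a twist we may assume $\chi=1$. So $N_bY_S=0$ whenever $b$ is disjoint from $S$.

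*Step 3. If $|S|=2r+1$ and $S'$ is paired, then $N_SY_{S'}=0$ on $V$.*

In a reduced pair some arc of $S$ is disjoint from $S'$, so the claim holds. The general case follows from Lemma 2.2.

As $V$ is simple, it is the sum of the spaces $Y_{S'}V$. Hence its degree is at most $2r$. ∎

**2.4.** Let $k\ge1$ and $n\ge4k+2$, and let $V$ be a module of degree at most $k$. For a system $S$ of size $k$ put $U_S=N_SV$.

Let $a_i$ and $d_i$ be the arcs of $\sigma_{3i-2}$ and $\sigma_{3i-1}$, for $1\le i\le k$. Put $A=\{a_1,\dots,a_k\}$ and $D=\{d_1,\dots,d_k\}$. We call $U=U_A$ the *top* of $V$.

Define $s_i,t_i,q_i,h_i$ as in 1.2, with $\sigma_{a_i},\sigma_{d_i}$ in place of $\sigma_2,\sigma_3$. We can extend $a_i,d_i$ to a chain of three arcs, with $a_i$ in the middle, which is disjoint from the other arcs of $A$. Lemma 1.2 then applies to $E=N_{A-a_i}V$. So $s_i$ and $t_i$ define an action of $\Lambda$ on $U$, and these $k$ actions commute.

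Let $B_k$ act by moving the triples of punctures $\{3i-2,3i-1,3i\}$ rigidly. This makes $U$ a module over $\Lambda\wr B_k$.

**Lemma** (a) For every $z\in KB_n$, the operator $N_Az$ acts on $U$ as an element of $\Lambda\wr B_k$.

(b) If $(t_1-1)\cdots(t_k-1)$ vanishes on $U$, then $N_{S'}N_S=0$ on $V$ for all systems $S,S'$ of size $k$.

*Proof.* We call the following maps *elementary*:

- a braid $\beta:U_S\to U_{\beta S}$;
- the map $N_c:U_S\to U_{S'}$, where $c$ meets $S$ only in one endpoint of an arc $a$, and $S'$ is obtained from $S$ by replacing $a$ with $c$.

We first show that $N_{S'}:U_S\to U_{S'}$ is always a linear combination of composites of elementary maps. Let $(S,S')$ be reduced. If an arc of $S'$ is disjoint from $S$, the map is zero. Otherwise it is a composite of $k$ elementary maps.

If we cut $c\in S'$, then (2.1) gives $N_c=\sigma_xN_y-N_cN_x$, so
$$N_{S'}=\sigma_xN_{S'_y}-N_cN_{S'_x}.$$
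Here $\sigma_x:U_{S'_y}\to U_{S'}$ and $N_c:U_{S'_x}\to U_{S'}$ are elementary. If we cut $c\in S$, we write $u\in U_S$ as
$$u=\sigma_x^{-1}u+\sigma_x^{-1}N_xu .$$
The summands are images of $u$ in $U_{S_y}$ and $U_{S_x}$ under composites of elementary maps. So Lemma 2.2 proves the claim. It applies to $N_A\beta=\beta N_{\beta^{-1}A}$ for every braid $\beta$.

Every elementary map of the second kind is conjugate to $N_{d_1}=h_1(t_1-1)s_1$ on $U$. Hence a composite of elementary maps from $U$ to $U$ is a product of operators $(t_1-1)s_1$ and of elements of the stabilizer $G$ of $A$.

To find generators of $G$, collapse each $a_i$ to a point. The kernel of the resulting homomorphism is generated by the $s_i$. Forgetting the other $n-2k$ punctures then maps $G$ onto $B_k$, and our copy of $B_k$ maps isomorphically. What remains is the braid group of $n-2k$ points in a disc with $k$ holes. It is generated by half twists and by one loop around each hole.

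Thus $G$ is generated by $B_k$, the $s_i$, the $q_i$, and the half twists along arcs disjoint from $A$. These half twists act trivially on $U$, since $V$ has degree at most $k$. By Lemma 1.2, $q_i$ acts as $t_is_i+s_it_i-s_i$. This proves (a).

Under the hypothesis of (b), we have $N_DN_A=0$ by (1.1). Every reduced pair is either conjugate to $(A,D)$ or has an arc disjoint from the other system. So (b) holds for reduced pairs, and in general by Lemma 2.2. ∎

**2.5. Proposition** Let $k\geq1$ and $n\ge4k+2$. The top of a simple $B_n$-module of degree $k$ is isomorphic to some $U(\gamma,W)$, where all $\gamma_i$ are colours. Two simple modules of degree $k$ with isomorphic tops are isomorphic.

*Proof.* Let $V$ be simple of degree $k$, and let $0\neq u\in U$. Then $N_A\,KB_n\,u=N_AV=U$. So $U$ is simple by Lemma 2.4(a).

The module $V$ is the sum of the $U_S$, and $N_AV\ne0$. By Lemma 2.4(b), $(t_1-1)\cdots(t_k-1)$ is nonzero on $U$. So all $\gamma_i$ are colours.

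Let $V'$ be a simple module of degree $k$ which is not isomorphic to $V$. By the density theorem there is $z\in KB_n$ which is zero on $V'$ and satisfies $N_AzU\ne0$. Apply Lemma 2.4(a) to $V\oplus V'$. We obtain an element of $\Lambda\wr B_k$ which annihilates the top of $V'$ but not the top of $V$. ∎

**2.6.** We now construct modules with a given top, by a variant of Lawrence's construction [La]. Let $\gamma$ be a $k$-tuple of colours, $m$ of them mobile, and let $W$ be a simple $B_\gamma$-module.

Place the punctures on a horizontal line inside the square $Q=[0,1]\times(0,1]$, whose bottom edge is missing. Let $X$ be the space of configurations of $k$ distinct points of $Q$ carrying the colours $\gamma_i$, where points of equal colour are not distinguished. We require that the points of fixed colour are punctures and the points of mobile colour are not.

As the punctures move, the spaces $X$ form a fibre bundle. We define a local system on its total space. For each colour, with parameter $\lambda$, consider the function $\prod(x-z)$, where $x$ runs over the points of this colour and $z$ over the unoccupied punctures. Use it to pull back the rank one system on $\mathbf C^*$ with monodromy $\lambda$. Take the tensor product of these systems with the one given by $W$.

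The Borel–Moore homology $\mathcal H(\gamma,W)$ of $X$ in degree $m$, with these coefficients, is a $B_n$-module.

**Proposition** Let $k\geq1$ and $n\ge4k+2$. The module $\mathcal H(\gamma,W)$ has degree at most $k$ and dimension at most $\binom{n+k-1}{k}w(\gamma,W)$. Its top is $U(\gamma,W\otimes\varepsilon)$, for a character $\varepsilon$ of $B_\gamma$ which does not depend on $W$. Exactly one composition factor $L_n(\gamma,W)$ has degree $k$, and it has the same top.

*Proof.* Draw a ray from each puncture straight down. Let $X_0\subset X$ be the closed subspace where all mobile points lie on the rays.

The complement of the rays and punctures in $Q$ is homeomorphic to a closed half plane. A configuration space of $j\geq1$ points in a closed half plane has a factor $[0,\infty)$, given by the height of the lowest point. So its Borel–Moore homology vanishes for all coefficients. Filtering $X$ by the number of mobile points off the rays, we see that $X_0\subset X$ induces an isomorphism on homology (compare [Bi3]).

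The space $X_0$ is a disjoint union of open $m$-cells. Their number is $[B_k:B_\gamma]/k!$ times
$$n(n-1)\cdots(n-k+m+1)\cdot n(n+1)\cdots(n+m-1).$$
This gives the bound for the dimension.

The same argument shows that we may replace $Q$ by a union of disjoint closed vertical strips which contains the rays. Then $\mathcal H(\gamma,W)$ splits into summands, according to the distribution of the points among the strips. A half twist inside a strip preserves each summand. It is the identity on the summands for which this strip contains no point. Taking $k+1$ standard arcs in different strips, we see that the degree is at most $k$.

Next take strips $Q_1,\dots,Q_k$, with $Q_i$ containing the punctures $3i-2,3i-1,3i$, and one further strip. Only the summands with one point in each $Q_i$ contribute to the top. By the Künneth formula, such a summand is the tensor product of $W$ with $k$ three-dimensional $B_3$-modules, one for each point. On these the half twist $\sigma_a$, $a=a_i$, acts by a $2\times2$ block as follows.

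- For a mobile point we get the unreduced Burau module, with block $\left(\begin{smallmatrix}1-\lambda&\lambda\\1&0\end{smallmatrix}\right)$; this fixes our convention for the direction of the monodromy. The image of $N_a$ is spanned by the class of the open arc $a$, and there $s=-\lambda$ and $t=0$.
- For a fixed point we get the monomial module with block $\left(\begin{smallmatrix}0&\lambda\\1&0\end{smallmatrix}\right)$. The image of $N_a$ is spanned by the two endpoints of $a$, and there $s^2=\lambda$ and $t\ne0$.

In both cases the image of $N_a$ is the colour of the point, as a $\Lambda$-module. So the top is induced from $\gamma_1\otimes\dots\otimes\gamma_k\otimes W$.

The top is spanned by products of cycles supported on the arcs $a_i$. A braid $\beta\in B_\gamma$ moves these arcs rigidly. It therefore acts by a permutation of the factors and by $\beta$ on $W$, times a scalar $\varepsilon(\beta)$. This scalar comes from orientations and from the rank one systems, so it does not depend on $W$. This determines the top $U$, which is simple.

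Take a composition series $(V_j)$, and let $j$ be minimal with $N_AV_j\ne0$. Then $N_AV_j=U$, so only the factor $V_j/V_{j-1}$ can have degree $k$. Its top is $U/(U\cap V_{j-1})$. We have $N_DU\ne0$ by (1.1), whereas $N_DV_{j-1}=0$. So the submodule $U\cap V_{j-1}$ of $U$ is proper, and hence zero. ∎

For $k=0$, we let $L_n(\gamma,W)$ be the trivial module.

**2.7. Main theorem** Let $K$ be an algebraically closed field.

(a) For $n\ge4k+2$, the simple $B_n$-modules of degree $k$ are exactly the modules $L_n(\gamma,W)$, where $\gamma$ is a $k$-tuple of colours and $W$ is a simple $B_\gamma$-module. They are pairwise nonisomorphic, apart from reordering the colours. Moreover,
$$\binom{n-2k}{k}\,w(\gamma,W)\ \le\ \dim L_n(\gamma,W)\ \le\ \binom{n+k-1}{k}\,w(\gamma,W).$$

(b) Let $n\geq5$. Every simple $B_n$-module of dimension less than $2^{[n/5]}$ is isomorphic to $\chi\otimes L_n(\gamma,W)$, for a character $\chi$ and data $(\gamma,W)$ with $k<[n/5]$. The character and the data are unique, up to isomorphism and reordering.

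*Proof.* Part (a) follows from Propositions 2.5 and 2.6, except for the lower bound. To prove the bound, consider the sequences $J=(j_1,\dots,j_k)$ with $j_1\ge1$, $j_{i+1}\ge j_i+3$ and $j_k\le n-2$. There are $\binom{n-2k}k$ of them. Put
$$N_J=N_{j_1}\cdots N_{j_k},\qquad N_J^+=N_{j_1+1}\cdots N_{j_k+1}.$$

Suppose $N_{J'}^+N_J\neq0$ on $L_n(\gamma,W)$. Then each $j_i'+1$ is within distance 1 of an entry of $J$, because the degree is $k$. By the spacing, different $i$ require different entries. Hence $j_i\ge j_i'$ for all $i$.

So the matrix of operators $(N_{J'}^+N_J)$ is block triangular. Each diagonal block is conjugate to $N_DN_A$, which has rank $w(\gamma,W)$ by (1.1) and 1.3. The matrix factors through $L_n(\gamma,W)$, and the bound follows.

Existence in (b) follows from (a) and Proposition 2.3. For the uniqueness of $\chi$, take a common eigenvector of the $[n/2]$ operators $\sigma_1,\sigma_3,\dots$. At most $k$ of its eigenvalues differ from $\chi$, and $2k<[n/2]$. ∎

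**2.8.** For $k=1$ we obtain the nontrivial composition factors of the Burau representations, and the $n$-dimensional monomial representations of Tong, Yang and Ma [TYM].

**Corollary** Let $n\ge55$.

(a) Up to a twist by a character, these modules and the trivial module are the only simple $B_n$-modules of dimension less than $(n-4)(n-5)/2$.

(b) Every faithful representation of $B_n$ has dimension at least $(n-4)(n-5)/2$.

*Proof.* For $n\geq55$ we have $\binom{n-4}2\le2^{[n/5]}$. We also have $\binom{n-2k}k\ge\binom{n-4}2$ for $2\le k<[n/5]$. This gives (a).

For (b), let $Z$ be the kernel of the Burau representation over $\mathbf Z[\lambda^{\pm1}]$. It is nontrivial [Bi1], consists of pure braids, and meets the centre trivially. Let $\Phi$ be the free group of pure braids in which only the last strand moves. Its centralizer in the pure braid group is the centre of $B_n$. Hence $Z\cap\Phi$ contains the nontrivial group $[Z,\Phi]$. As a nontrivial normal subgroup of $\Phi$, the group $Z\cap\Phi$ is free and nonabelian.

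The commutator subgroup of $Z\cap\Phi$ acts trivially on all modules in (a), because pure braids act diagonally on the monomial ones. So it acts unipotently in every representation of dimension less than $(n-4)(n-5)/2$. Its image is then nilpotent, and the representation is not faithful. ∎

**2.9. Remarks** 1. For $k=2$ the group $B_\gamma$ is infinite cyclic, so $W$ is a single scalar. Two equal mobile colours give the Lawrence–Krammer–Bigelow representations or their composition factors. For generic parameters these are faithful, of dimension $n(n-1)/2$ ([Bi2], [Kr]). So the bound in Corollary 2.8(b) is sharp up to a term linear in $n$.

2. Fix $\epsilon>0$ and let $n$ be large. A simple module of dimension at most $(1-\epsilon)n^3$ has $k\le3$, and $w(\gamma,W)\le5$ if $k=3$. So either $W$ is one-dimensional, or $W$ is a simple $B_3$-module of dimension at most 5. Together with the list in [TW], Theorem 2.7 is therefore completely explicit in this range. In general, it reduces the classification to braid groups on $k$ strands.

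3. Over $\mathbf C$, the simple $B_n$-modules were classified by Formanek [F] up to dimension $n-1$. Dimension $n$ was treated in [S1] and [FLSV], and dimension $n+1$ in [S2]. These papers already exploit commuting generators and the ranks of the $\sigma_i-\chi$. For symmetric groups, the analogous description of the modules of small dimension is due to Rasala [R] and James [J].

4. The modules in 2.6 belong to the family of constructions of Lawrence [La] and of Long and Moody (see [Lo], [BLM]). Theorem 2.7 says that this family accounts for all simple modules below an exponential bound. Our degree is close in spirit to the degree of a polynomial functor, which Soulié [So] related to the Long–Moody construction. The cutting of arcs is modelled on the calculus of forks in [Bi2] and on Hatcher's surgery [H].

5. An exponential bound is needed in Theorem 2.7(b). Over $\mathbf C$, the spin representations of $B_n$ are simple of dimension $2^{[(n-1)/2]}$, and their twists all have degree at least $[(n-1)/2]$. We do not know whether the base $2^{1/5}$ can be raised to any number below $2^{1/2}$.

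## 3. An Application to Mapping Class Groups

**3.1.** We now apply the same method to a closed oriented surface $\Sigma$ of genus $g$, with mapping class group $\Gamma_g$. For a compact connected surface $F$, the group $\operatorname{Mod}(F)$ is understood to fix the boundary pointwise. Let $T_c$ be the Dehn twist along a simple closed curve $c$. We use the following facts (see [FM], Chapters 4 and 5).

(i) If $F$ has genus at least 3, then $\operatorname{Mod}(F)$ is perfect.

(ii) If $F$ has genus at least 2, then $\operatorname{Mod}(F)$ is generated by the twists along finitely many nonseparating curves which meet pairwise at most once.

(iii) Let $F$ have genus at least 2, and let $F^+$ be an oriented surface obtained by attaching disjoint bands to $F$. Then $\operatorname{Mod}(F^+)$ is generated by the twists along curves $x$ of the following kind: $x$ passes along at most one band, and only once, and $x\cap F$ is a curve or an arc which does not separate $F$.

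Statement (iii) can be read off from the standard generating set in (ii), whose curves intersect in the pattern of a tree. Attach a single band, and let $\alpha$ be the arc cutting across it. This arc is nonseparating in $F^+$, and it meets either one or two boundary components. In both cases it is equivalent, under a homeomorphism, to an arc which crosses one end curve $x$ of the tree once and misses the other generators.

So $\operatorname{Mod}(F^+)$ is generated by $\operatorname{Mod}(F)$ and $T_x$. The arc $x\cap F$ does not separate $F$, since it meets another generator once. All such curves $x$ are equivalent under $\operatorname{Mod}(F)$, so any of them may be used. For several bands we argue by induction, choosing $x$ to avoid the earlier bands.

In this chapter a *system* is a set $S$ of disjoint curves with connected complement. Let $\Sigma_S$ be the surface cut along $S$. The group $\Gamma_g$ is transitive on the ordered and oriented systems of a given size. We put $N_c=T_c-1$, and define $N_S$ and the degree of a module as in 2.1.

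**3.2.** Fix $k\ge1$, and assume $g\ge4k+5$. A class $\mathcal P$ of systems of size $k$ is called *closed* if it obeys the following rule. Suppose that $S'\cup\{c\}$ is a system of size $k$, and that $T_c$ lies in the subgroup of $\operatorname{Mod}(\Sigma_{S'})$ generated by the $T_x$ with $S'\cup\{x\}\in\mathcal P$. Then $S'\cup\{c\}\in\mathcal P$.

A system *follows from* a class if it belongs to the smallest closed class containing that class.

Fix disjoint one-holed tori $\Theta_1,\dots,\Theta_k$ in $\Sigma$. Call a system *split* if none of its curves meets two of them.

**Lemma** Every system of size $k$ follows from the split systems.

*Proof.* Let $\Omega\subset\Sigma$ be a subsurface of genus $p=2k+2$ with one boundary component. Call $S$ *$\Omega$-simple* if each of its curves meets $\partial\Omega$ in at most two points. Call it *$\Omega$-connected* if, in addition, $\Omega\setminus S$ is connected. Both notions are understood up to isotopy.

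For an $\Omega$-simple system, $\Omega\setminus S$ has at most $k+1$ components. The sum of their genera is at least $p-k=k+2$. So some component has genus at least 2.

*Step 1. Every $\Omega$-simple system follows from $\Omega$-connected ones.*

We use induction on the number of components of $\Omega\setminus S$. Let $\Omega_1$ be a component of genus at least 2. If it is not the only one, there is $c\in S$ such that $c\cap\Omega$ has $\Omega_1$ on one side and another component $\Omega_2$ on the other side.

Let $F$ be the component of $\Omega\setminus(S-c)$ formed by $\Omega_1$ and $\Omega_2$. If $c$ leaves $\Omega$, attach a band to $F$ along $c\setminus\Omega$. By (ii) or (iii), $T_c$ is a product of twists $T_x^{\pm1}$, where $x\cap\Omega$ is a single curve or arc which does not separate $F$. Replacing $c$ by such an $x$ gives an $\Omega$-simple system with fewer components.

*Step 2. Let $\mathcal L$ be a finite union of disjoint arcs outside $\Omega$, with ends on $\partial\Omega$. Every $\Omega$-connected system follows from $\Omega$-connected systems disjoint from $\mathcal L$.*

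We use induction on $|S\cap\mathcal L|$. On an arc of $\mathcal L$ which meets $S$, take the crossing nearest to one end, and let $c\in S$ be the curve through it. Push $c$ along this arc into $\Omega$. Then $c\setminus\Omega$ consists of one or two arcs, which together have one crossing fewer with $\mathcal L$ than $c$ had.

Attach these arcs as bands to $F=\Omega\setminus(S-c)$, which is connected of genus at least 2. By (iii), $T_c$ is a product of twists $T_x^{\pm1}$ such that $(S-c)\cup\{x\}$ is $\Omega$-connected and has fewer crossings with $\mathcal L$.

*Step 3. Let $\Omega'$ be a second such subsurface, disjoint from $\Omega$. Every $\Omega$-connected system follows from $\Omega'$-connected ones.*

Choose an arc with ends on $\partial\Omega$ which cuts off from $\Sigma\setminus\Omega$ a subsurface isotopic to $\Omega'$. An $\Omega$-connected system disjoint from this arc is $\Omega'$-simple. So Steps 2 and 1 give the claim.

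*Step 4. Every system follows from $\Omega$-connected ones.*

Let $\Omega$ and $\Omega'$ consist of the first $p$ and the last $p$ standard handles of $\Sigma$. By Step 3, the same class of systems follows from the $\Omega$-connected ones as from the $\Omega'$-connected ones.

Since $g\ge2p+1$, each of Lickorish's generators of $\Gamma_g$ is supported outside $\Omega$ or outside $\Omega'$. Hence this class is invariant under $\Gamma_g$. It is not empty, so it contains all systems of size $k$. By conjugation, the same holds for every choice of $\Omega$.

Finally, choose $\Omega$ disjoint from the $\Theta_i$. Apply Step 2 to $k$ arcs which cut off from $\Sigma\setminus\Omega$ disjoint subsurfaces, one containing each $\Theta_i$. A curve of an $\Omega$-connected system has at most one piece outside $\Omega$. So such a system is split if it avoids these arcs. ∎

**3.3.** Let $V$ be a $\Gamma_g$-module of degree at most $k$. Put $U_S=N_SV$ for $|S|=k$. By (ii), $\operatorname{Mod}(\Sigma_S)$ acts trivially on $U_S$. This applies in particular to $T_c$ for $c\in S$.

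Let $c\in S$, and choose a curve $d$ which meets $c$ once and is disjoint from $S-c$. Extend $c,d$ to a chain of three curves in $\Sigma_{S-c}$, with $c$ in the middle. Lemma 1.2 applies to $E=N_{S-c}V$, and here $s=1$ on $U_S$. So
$$t_c=1+N_cT_d$$
is an idempotent on $U_S$. It does not depend on $d$, since $\operatorname{Mod}(\Sigma_S)$ is transitive on the possible curves $d$. By (1.1) and Lemma 1.2 we have, on $U_S$,
$$N_d=h\,(t_c-1),\qquad T_dT_c^2T_d=2t_c-1.\tag{3.1}$$
Here $h$ carries $c$ to $d$ and fixes $S-c$. The mapping class $T_dT_c^2T_d$ reverses the orientation of $c$ and fixes the other curves of $S$.

Choose nonseparating curves $a_i\subset\Theta_i$, put $A=\{a_1,\dots,a_k\}$, and call $U_A$ the top of $V$. Let $\tilde U\subset U_A$ be a subspace invariant under the stabilizer of $A$. Assume that either $\tilde U=U_A$, or all $t_{a_i}$ vanish on $\tilde U$. Let $\tilde V$ be the submodule generated by $\tilde U$.

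**Lemma** We have $N_A\tilde V\subset(1-t_{a_i})\tilde U\subset\tilde U$ for every $i$.

*Proof.* Put $\tilde U_{fA}=f\tilde U$ for $f\in\Gamma_g$. These spaces span $\tilde V$.

Fix a system $S'$ of size $k-1$. For a nonseparating curve $x$ in $\Sigma_{S'}$ write $\tilde U_x=\tilde U_{S'\cup\{x\}}$, and let $\tilde E$ be the sum of all $\tilde U_x$. Given such a curve $c$, choose curves $x_1=c,x_2,\dots$ as in (ii) for $\Sigma_{S'}$.

By (3.1), $N_{x_i}\tilde U_{x_j}$ equals $(1-t_{x_i})\tilde U_{x_i}$ if the two curves meet, and it is zero otherwise. So $\sum_j\tilde U_{x_j}$ is invariant under $\operatorname{Mod}(\Sigma_{S'})$, and hence equals $\tilde E$. We conclude that
$$N_c\tilde E=(1-t_c)\tilde U_c.\tag{3.2}$$

There is a subspace $E$, invariant under $\operatorname{Mod}(\Sigma_{S'})$, such that $\tilde U_x=N_xE$ for all $x$. If $\tilde U=U_A$, take $E=N_{S'}V$. In the other case take $E=\tilde E$ and use (3.2).

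If $T_c$ lies in the group generated by certain $T_x$, then $N_cE\subset\sum N_xE$. Therefore the systems $S$ for which $\tilde U_S$ lies in the span of the spaces belonging to split systems form a closed class. By Lemma 3.2, $\tilde V$ is spanned by the $\tilde U_S$ with $S$ split.

Let $S$ be split. If it misses some $\Theta_j$, then $T_{a_j}$ acts trivially on $\tilde U_S$, and $N_A\tilde U_S=0$. Otherwise each $\Theta_j$ meets exactly one curve of $S$. We then apply the factors $N_{a_j}$ one at a time, with $N_{a_i}$ last. By (3.2), each factor replaces the curve meeting $\Theta_j$ with $a_j$, and the result lies in $(1-t_{a_i})\tilde U$. ∎

**3.4. Theorem** Let $K$ be an algebraically closed field, let $g\ge9$, and put $H=H_1(\Sigma,K)$. Every simple $\Gamma_g$-module $V$ of dimension less than $2^{[g/3]}$ is a composition factor of $H^{\otimes k}$ for some $k<g/6$. In particular, the action factors through $Sp(2g,\mathbf Z)$.

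*Proof.* Let $M=[g/3]$. Apply Lemma 1.1 to the mapping class groups of $M$ disjoint subsurfaces of genus 3, each with one boundary component. They are perfect by (i). So $V$ has degree $k\le(M-1)/2$. This gives $4k+5\le2M+3\le g$. If $k=0$, then $V$ is trivial, so assume $k\ge1$.

Take $\tilde U=U_A$ in Lemma 3.3. Then $\tilde V=V$, so $U_A\subset(1-t_{a_i})U_A$. As $t_{a_i}$ is idempotent, it vanishes on $U_A$.

The stabilizer of $A$ acts on $U_A$ through the group of signed permutations of the oriented curves $a_i$. By (3.1), the reversal of one curve acts as $-1$. So $U_A$ is a module over the group algebra of the symmetric group $S_k$.

The module $H^{\otimes k}$ has degree $k$. Its top has the basis $a_{\pi(1)}\otimes\dots\otimes a_{\pi(k)}$, $\pi\in S_k$, on which the $t_{a_i}$ vanish and reversals act as $-1$. Thus its top is the regular $S_k$-module, which contains every simple $S_k$-module as a submodule.

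Choose a simple submodule of $U_A$ and embed it in the top of $H^{\otimes k}$. Let $\tilde U$ be the graph of this embedding, viewed in the top of $V\oplus H^{\otimes k}$. Let $\tilde V$ be the submodule it generates. Lemma 3.3 gives $N_A\tilde V\subset\tilde U$.

Since $\tilde U\cap V=0$ and $N_AV\ne0$, the module $\tilde V$ does not contain $V$. As $V$ is simple, $\tilde V\cap V=0$. So $\tilde V$ embeds in $H^{\otimes k}$, and it projects onto $V$. ∎

**Corollary** Let $g\ge9$, and consider representations of $\Gamma_g$ of dimension less than $2^{[g/3]}$, simple or not.

(a) The Torelli group acts unipotently in each of them. In particular, none is faithful.

(b) In characteristic 0, the simple ones are restrictions of irreducible algebraic representations of $Sp(2g)$. The unitary ones are trivial.

*Proof.* The Torelli group acts trivially on all composition factors, so its image is nilpotent. It contains nonabelian free groups ([FM], Theorem 3.14, applied to two separating twists). This proves (a).

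For (b), note that $Sp(2g,\mathbf Z)$ is Zariski dense in $Sp(2g)$. Moreover, Dehn twists act unipotently on $H^{\otimes k}$, and a unipotent unitary operator is the identity. ∎

**3.5.** Over $\mathbf C$, Franks and Handel [FH] and Korkmaz [Ko] determined the representations of $\Gamma_g$ up to dimension $2g$. Kaufmann, Salter, Zhang and Zhong [KSZZ] reached dimension $3g-3$. The lower bounds for faithful representations in [Ko] and [Br] are also linear in $g$. The use of commuting perfect subgroups goes back to [FH] and [Ko]. Step 4 in 3.2 is a form of Putman's argument for proving connectivity [P].

As for the braid groups, an exponential bound is needed. The Weil representation of $Sp(2g,\mathbf F_3)$ gives a simple complex $\Gamma_g$-module of dimension $(3^g-1)/2$ on which nonseparating Dehn twists have order 3. It is therefore not a composition factor of any $H^{\otimes k}$. Our results do not decide whether $\Gamma_g$ has a faithful representation of larger dimension.
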